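\documentclass[10pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,a4wide,hyperref}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dev}{dev}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{remark*}{Remark}
\newtheorem*{example}{Example}

\title{Self-sustained oscillations on graphs of bounded degree\\ for a class of spin systems with dissipation}
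\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that the limit cycles of mean-field spin dynamics survive when each spin interacts with a fixed finite number $D$ of neighbours. The result covers every linearly stable cycle of every finite-state model with smooth positive rates, with or without dissipation, once $D$ is large enough. On the $D$-regular tree the system has an exactly time-periodic law, which attracts nearby product laws with asymptotic phase. On random $D$-regular graphs with $n$ vertices the order parameter performs the same oscillation for a time exponential in $n$. For the nearest-neighbour Ising model with dissipation, at any fixed temperature below the mean-field critical one, the oscillation emerges from every initial configuration and describes the stationary process. The proofs rest on a closed equation for the dynamics on the tree, whose distance from the mean-field equation is small uniformly in time.
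\end{abstract}

\section{Introduction}

A large population of noisy units can keep a rhythm that no single unit possesses. Most rigorous results on this phenomenon concern mean-field models, where a law of large numbers gives a closed equation and the rhythm is a limit cycle of that equation \cite{Sch,DL,LP}. A basic example is the Curie-Weiss model with dissipation of Dai Pra, Fischer and Regoli \cite{DFR}. Collet and Kraaij \cite{CK} described its phase diagram for general flip rates, together with its moderate deviations. Further variants and fluctuation results are in \cite{AT,CF,DT}.

In these models every unit sees all the others. We ask whether the rhythm survives when each unit sees a \emph{bounded} number of them. The local field then stays random in the thermodynamic limit, and it is correlated with the past of the spin on which it acts. The mean-field approximation makes an error of fixed size, and along a cycle nothing prevents such errors from accumulating in the phase. The answer depends on the graph: finite-state systems with finite range on $\bZ$ never oscillate \cite{Mou,RV}.

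Three lines of work come close to this question. First, for the Ising model with dissipation and nearest-neighbour interaction, Cerf, Dai Pra, Formentin and Tovazzi \cite{CDFT} obtained a rhythm in dimension one, in a limit where the temperature vanishes as the system grows. Periodic laws at fixed parameters were constructed on lattices in \cite{MS,JK,JKo}, using an underlying rotation symmetry and dynamics adapted to it. Second, on graphs whose degree \emph{diverges} the mean-field equation remains valid on bounded time intervals \cite{DGL,OR}, and on long ones for the Kuramoto model \cite{Cop}. Third, on locally tree-like graphs of \emph{bounded} degree the limiting dynamics is described by the dynamic cavity method \cite{KM} and by local-field equations \cite{LRW}; see also \cite{GR}. These are equations for the law of whole trajectories. As far as we know, no periodic solution has been derived from them for a model without rotation symmetry.

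Our aim is to show that mean-field oscillations persist at a large but fixed degree, with the rates of the given model and at fixed values of its parameters. We find the following.

\begin{itemize}
\item On the regular tree the one-site law is governed by a closed equation. It differs from the mean-field equation by a term with exponentially fading memory that is small in Lipschitz norm (Theorem~\ref{thm:closure}).
\item Every linearly stable mean-field cycle gives an exactly periodic, attracting law on the tree (Theorem~\ref{thm:tree}). No symmetry, monotonicity or Gibbs structure is needed.
\item On random regular graphs with $n$ vertices this oscillation lasts for a time $e^{cn}$, and it keeps its phase for a time $n^{\gamma}$ (Theorem~\ref{thm:graphs}).
\item For the Ising model with dissipation, both phases found in \cite{DFR} hold on these graphs, from every initial configuration and in the stationary state (Theorem~\ref{thm:ising}).
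\end{itemize}

We write the dynamics so that a spin is updated after looking at a few randomly chosen neighbours, and we follow these dependencies backwards in time. In mean field this gives a recursive tree process \cite{MSS}. On a directed tree distinct in-neighbours of a vertex are independent, a fact exploited in \cite{DGZ}. On an undirected tree the dependencies return and meet, and in the oscillating phase they do not die out. We cut them at the edges that are used exactly once. The piece attached to the root turns out to be finite and usually trivial, and the remaining pieces are conditionally independent. Cutting at such edges is inspired by regeneration for random walks on trees \cite{LPP} and by the pivotal bonds of the lace expansion \cite{HS}. That a branching process on a tree can survive while leaving every finite set is familiar from \cite{Pem}.

Section~\ref{s:results} contains the model and the statements. Section~\ref{s:proofs} derives them from a system of equations on the tree, which is the key step and is established in Section~\ref{s:core}. Appendix~\ref{a:memory} treats limit cycles perturbed by a memory term. Appendix~\ref{a:aux} contains the representation of the rates and the linear stability of the cycle of \cite{DFR}.

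\section{Model and main results}\label{s:results}

\subsection{Notation and definitions}

Let $S$ be a finite set, let $\cP\subset\bR^S$ be the set of probability (row) vectors on $S$, and put $\cZ=\cP\times\cP$. The Euclidean norm is $|\cdot|$. For a function $f$ on $\bR$ we write
\[
f^*(t)=\sup_{s\ge0}e^{-as}|f(t-s)|,
\]
where $a>0$ is the constant of Theorem~\ref{thm:closure}. Positive constants $c,C$ may change from line to line. They never depend on the size of the graph or on the initial condition.

The $D$-regular tree is $\bT_D$. For a finite simple $D$-regular graph $G$, we let $\lambda(G)$ be the $\ell^2$ norm of the transition matrix of simple random walk, restricted to functions of mean zero.

\begin{definition}
A non-constant $T$-periodic solution $p$ of a differential equation on $\cZ$ is a \emph{linearly stable cycle} if, on the affine hull of $\cZ$, its Floquet multiplier $1$ is simple and all the others have modulus less than $1$. Its \emph{basin} is the set of points whose trajectory approaches the orbit of $p$.
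\end{definition}

\subsection{Description of the model}

Each vertex $v$ of a $D$-regular graph carries a spin $\sigma_v\in S$ and a memory variable $h_v\in\cP$. Put $m_v=D^{-1}\sum_{w\sim v}\delta_{\sigma_w}\in\cP$ and fix $\kappa>0$. The dynamics is
\begin{equation}\label{e:model}
\sigma_v:\ s\longrightarrow s'\quad\text{at rate }\Gamma_{ss'}(m_v,h_v),\qquad\qquad \dot h_v=\kappa\,(m_v-h_v).
\end{equation}

\begin{assumption}
For $s\neq s'$ the function $\Gamma_{ss'}$ is strictly positive and $C^\infty$ on a neighbourhood of $\cZ$.
\end{assumption}

This assumption is in force throughout. The rates are bounded and Lipschitz, so the usual construction by Poisson processes gives a Feller process on $(S\times\cP)^V$, unique in law, where $V$ is the vertex set. Rates that do not depend on $h$ give an ordinary nearest-neighbour particle system.

Let $\Gamma(m,h)$ be the matrix with these off-diagonal entries and zero row sums. The mean-field equation is
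\begin{equation}\label{e:mf}
\dot m=m\,\Gamma(m,h),\qquad \dot h=\kappa\,(m-h),
\end{equation}
which we abbreviate as $\dot z=F(z)$, with $z=(m,h)\in\cZ$. The \emph{product initial condition} $(m,h)$ is the one where the spins are independent with law $m$ and $h_v=h$ for every $v$.

\begin{example}[Ising model with dissipation]
Take $S=\{-1,+1\}$ and identify $\cP$ with $[-1,1]$ through the mean. For $\beta>0$ the local field $\zeta_v=\beta(m_v-h_v)$ satisfies
\[
\dd\zeta_v=-\kappa\,\zeta_v\,\dd t+\beta\,\dd m_v .
\]
Let $\sigma_v$ flip at rate $1-\tanh(\sigma_v\zeta_v)$. This is the model of \cite{DFR} without noise in the field, with the global magnetization replaced by that of the neighbours. Other smooth positive functions of $\sigma_v\zeta_v$ give the models of \cite{CK}.
\end{example}

\subsection{Closed equation and periodic behaviour}

For measurable $x:\bR\to\cP$, let $h^x(t)=\int_0^\infty\kappa e^{-\kappa s}x(t-s)\,\dd s$, and let $\Phi(x)$ be the solution $y:\bR\to\cP$ of
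\[
\dot y=y\,\Gamma(x,h^x).
\]
It is unique because the rates are bounded below. It is the law of one spin driven by the input $x$. On the whole time axis, \eqref{e:mf} reads $x=\Phi(x)$.

For the process on $\bT_D$ with a product initial condition, put $Z(t)=(X(t),H(t))=\bE\,(\delta_{\sigma_v(t)},h_v(t))$. This does not depend on $v$.

\begin{theorem}[Closed equation on the tree]\label{thm:closure}
There are $a\in(0,\kappa)$, $C$ and $D_0$, depending only on $\Gamma$ and $\kappa$, with the following property. Let $D\ge D_0$ and $\eps=CD^{-1/6}$. There are maps $R$ and $R'$ from measurable functions $\bR\to\cP$ to functions $\bR\to\bR^S$, which commute with time shifts and both satisfy
\begin{equation}\label{e:Rsmall}
|R(x)(t)|\le\eps,\qquad |R(x)(t)-R(\tilde x)(t)|\le\eps\,(x-\tilde x)^*(t).
\end{equation}
For every product initial condition there is $x:\bR\to\cP$ such that, for all $t\ge0$,
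\begin{equation}\label{e:closed}
x(t)=\Phi(x)(t)+R(x)(t)+O(e^{-at}),\qquad X(t)=\Phi(x)(t)+R'(x)(t)+O(e^{-at}).
\end{equation}
The error terms are bounded by $Ce^{-at}$.
\end{theorem}

The maps $R$ and $R'$ do not depend on the initial condition, and the errors vanish as $t\to\infty$ at fixed $D$. This makes exact statements about long times possible. In the next two theorems, $p$ is a linearly stable cycle of \eqref{e:mf} with period $T$, and $\cK$ is a compact subset of its basin.

\begin{theorem}[Periodic law on the tree]\label{thm:tree}
For all sufficiently large $D$, the process on $\bT_D$ has a non-constant orbit $(\mu^D_t)_{t\in\bR}$ of automorphism-invariant laws, periodic with some period $T_D$. Let $p_D(t)$ be the mean of $(\delta_{\sigma_v},h_v)$ under $\mu^D_t$.
\begin{enumerate}[(a)]
\item As $D\to\infty$, we have $T_D\to T$ and $p_D\to p$ locally uniformly.
\item For every product initial condition in $\cK$ there is $\theta$ such that $|Z(t)-p_D(t+\theta)|\le Ce^{-ct}$. Moreover, the law of the process at time $t+kT_D$ converges weakly to $\mu^D_{t+\theta}$ as the integer $k$ tends to infinity.
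\end{enumerate}
\end{theorem}

We turn to finite graphs. The degree $D$ stays fixed while the number $n$ of vertices grows.

\begin{assumption}\label{ass:graphs}
The graphs $G_n$ are $D$-regular, have $n$ vertices, and satisfy $\lambda(G_n)\le\lambda_0$. For some $\alpha>0$, the ball of radius $\alpha\log n$ is a tree around all but $n^{1-\alpha}$ vertices.
\end{assumption}

Given $\lambda_0>0$ and $D$ large, uniformly random $D$-regular graphs satisfy this with probability tending to one. Indeed, with such probability $\lambda(G_n)\le(2\sqrt{D-1}+1)/D$ by \cite{Fr}, and a given ball of radius $r$ contains a cycle with probability $O(D^{2r+2}/n)$. The non-bipartite Ramanujan graphs of \cite{LPS} are deterministic examples. All probabilities below refer to the process on a given graph.

The order parameter, and its distance from the periodic motion over a window of length $\ell$, are
\[
Z_n(t)=\frac1n\sum_{v\in G_n}\big(\delta_{\sigma_v(t)},h_v(t)\big),\qquad
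\rho_\ell(t)=\inf_\theta\sup_{0\le s\le\ell}|Z_n(t+s)-p_D(\theta+s)| .
\]

\begin{theorem}[Oscillations on finite graphs]\label{thm:graphs}
There are $D_0$ and $\lambda_0>0$ such that the following holds for $D\ge D_0$, under Assumption~\ref{ass:graphs}, for every product initial condition in $\cK$.
\begin{enumerate}[(a)]
\item For all $\delta,\ell>0$ there are $t_0,c>0$ such that, for large $n$,
\[
\PR\big[\rho_\ell(t)\le\delta\text{ for all }t\in[t_0,e^{cn}]\big]\ge1-e^{-cn}.
\]
\item There is $\gamma>0$ such that $\sup_{t\le n^\gamma}|Z_n(t)-Z(t)|\le n^{-\gamma}$ with probability tending to one.
\end{enumerate}
\end{theorem}

For the Ising model with dissipation put $\beta_{\mathrm c}=1+\kappa/2$. If $\beta<\beta_{\mathrm c}$, the origin attracts every solution of \eqref{e:mf}. If $\beta>\beta_{\mathrm c}$, one periodic orbit attracts every solution other than the origin. These facts are proved in \cite[Sect.~3]{DFR}; see also \cite[Thm.~2.5]{CK}.

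\begin{theorem}[Phases of the Ising model with dissipation]\label{thm:ising}
Fix $\kappa>0$ and $\beta\ne\beta_{\mathrm c}$. There are $D_0$ and $\lambda_0>0$ such that the following holds for $D\ge D_0$, under Assumption~\ref{ass:graphs}. Given $\delta,\ell,\eta>0$, there are $c,t_0>0$ such that, for large $n$ and every initial configuration in $(S\times\cP)^{G_n}$:
\begin{enumerate}[(I)]
\item if $\beta<\beta_{\mathrm c}$, then $\PR[|Z_n(t)|>\delta]\le e^{-cn}$ for all $t\ge t_0$;
\item if $\beta>\beta_{\mathrm c}$, then the mean-field cycle is linearly stable, so that Theorems~\ref{thm:tree} and \ref{thm:graphs} apply to it, and $\PR[\rho_\ell(t)>\delta]\le e^{-cn}$ for all $t\ge e^{\eta n}$.
\end{enumerate}
In case (II), under any sequence of stationary laws, $Z_n$ converges in law, locally uniformly in time, to $p_D(\cdot+\Theta)$ with $\Theta$ uniform on $[0,T_D]$.
\end{theorem}

\begin{remark*}
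The thresholds $D_0$ and $\lambda_0$ depend on the model and on $\cK$. We do not treat small degrees or the immediate neighbourhood of $\beta_{\mathrm c}$ at a given $D$. The proofs use the expansion and the local tree structure of the graph, and they do not apply to $\bZ^d$.
\end{remark*}

\section{Proofs}\label{s:proofs}

\subsection{Proof of Theorem~\ref{thm:closure}}

To handle finite graphs we need a version of the theorem for inhomogeneous initial conditions. For a family $x=(x_e)$ indexed by directed edges, put $x_{[v]}=D^{-1}\sum_{w\sim v}x_{(v,w)}$. On functions of a directed edge, define
\[
(B_0f)_{(u,v)}=f_{(v,u)},\qquad (B_1f)_{(u,v)}=\frac1{D-1}\sum_{w\sim v,\,w\neq u}f_{(v,w)},\qquad B_j=B_1^{\,j}\quad(j\ge1).
\]
On a finite regular graph these matrices are doubly stochastic, so they are contractions of $\ell^2$.

\begin{proposition}\label{p:messages}
There are $a\in(0,\kappa)$, $C$, $L$ and $D_0$, depending only on $\Gamma$ and $\kappa$, such that the following holds for $D\ge D_0$ and $\eps=CD^{-1/6}$. Start the process on $\bT_D$ from independent spins and deterministic $h_v(0)$, and let $X_v(t)$ be the law of $\sigma_v(t)$. There is a family of measurable functions $x_e:\bR\to\cP$, invariant under the automorphisms that preserve the initial law, such that for $t\ge0$
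\begin{equation}\label{e:messages}
x_{(u,v)}=\Phi(x_{[v]})+R_{(u,v)}(x)+O(e^{-at}),\qquad X_v=\Phi(x_{[v]})+R'_v(x)+O(e^{-at}),
\end{equation}
with errors at most $Ce^{-at}$. Moreover:
\begin{enumerate}[(a)]
\item The maps $R_e$ and $R'_v$ are bounded by $\eps$, do not depend on the initial condition, and commute with time shifts and with automorphisms.
\item There are measures $\nu,\nu_0,\nu_1,\dots$ on $[0,\infty)$ with $\int e^{as}\nu(\dd s)\le L$ and $\sum_j\int e^{as}\nu_j(\dd s)\le\eps$ such that
\begin{align*}
|\Phi(y)-\Phi(\tilde y)|(t)&\le\int|y-\tilde y|(t-s)\,\nu(\dd s),\\
|R_e(x)-R_e(\tilde x)|(t)&\le\sum_{j\ge0}\int\big(B_j|x-\tilde x|(t-s)\big)_e\,\nu_j(\dd s).
\end{align*}
The map $R'_v$ obeys the second bound averaged over $e=(u,v)$, $u\sim v$.
\item Let $g:[0,\infty)\to\bR^S$ be measurable, with coordinates summing to zero and $\|g\|_\infty$ small. Add $g_{s'}(t)$ to each rate $\Gamma_{ss'}$. Then all of the above, apart from commutation with time shifts, holds with the same constants for maps $\Phi^g,R^g_e,R'^{\,g}_v$. Here $\Phi^g(x)$ solves $\dot y=y\,\Gamma(x,h^x)+g$, and $|R^g_e(x)-R_e(x)|\le\eps\|g\|_\infty$. The functions $x_e$ are unchanged up to the first time at which $g\neq0$.
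\end{enumerate}
\end{proposition}

The proposition is proved in Section~\ref{s:core}. For a product initial condition all the $x_e$ coincide, because automorphisms act transitively on directed edges. Let $R$ and $R'$ be the restrictions of $R_e$ and $R'_v$ to families that do not depend on the edge. Then (a) and (b) give \eqref{e:Rsmall}, and \eqref{e:messages} gives \eqref{e:closed}. \qed

\medskip

All terms are bounded, so after enlarging $C$ the equations for $x$ in \eqref{e:closed} and \eqref{e:messages} hold for every $t\in\bR$.

\subsection{Proof of Theorem~\ref{thm:tree}}

\paragraph{Tree averages.} Take a configuration on a finite connected $D$-regular graph $G$, lift it to the universal cover $\bT_D$, and run the process there. The mean of $(\delta_{\sigma_v(t)},h_v(t))$ depends only on the projection of $v$. We call its average over $G$ the \emph{tree average} of the configuration and denote it again by $Z=(X,H)$. The function $Z$ of a product initial condition also counts as a tree average. In both cases $\dot H=\kappa(X-H)$.

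\begin{lemma}\label{l:homog}
Let $\lambda_0=\min\{1/2,1/(2L)\}$. If $D$ is large and $\lambda(G)\le\lambda_0$, every tree average satisfies \eqref{e:closed} for some $x$. The constant in the error does not depend on $D$ or $G$.
\end{lemma}

\begin{proof}
The $x_e$ of Proposition~\ref{p:messages} are invariant under deck transformations, so we index them by the directed edges of $G$. For a family $f$ indexed by the vertices or directed edges of $G$, let $\bar f$ be its average and $\dev f$ the root mean square of $|f-\bar f|$. The root mean square distance to any other constant is at least $\dev f$. The families $(x_e)$ and $(x_{[v]})$ have the same average $\bar x$. Put
\[
u_1(t)=\sup_{s\le t}e^{as}\dev(x_{[v]}(s)),\qquad u_2(t)=\sup_{s\le t}e^{as}\dev(x_e(s)).
\]
Both are finite and nondecreasing. Compare $x$ with the constant family $\bar x$. By (b) and Minkowski's inequality, in root mean square at time $t$, the term $\Phi(x_{[v]})$ is within $Le^{-at}u_1(t)$ of $\Phi(\bar x)$. Likewise $R_e(x)$ and $R'_v(x)$ are within $\eps e^{-at}u_2(t)$ of $R(\bar x)$ and $R'(\bar x)$. The first equation of \eqref{e:messages} therefore gives
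\[
u_2\le Lu_1+\eps u_2+C .
\]
Now average that equation over the neighbours $v$ of a fixed $u$. The left side becomes $x_{[u]}$, and the transition matrix of the random walk is applied to $v\mapsto\Phi(x_{[v]})$. Hence
\[
u_1\le\lambda(G)Lu_1+\eps u_2+C .
\]
If $(2L+1)\eps\le1/2$, the two inequalities bound $u_1$ and $u_2$ by a constant. Averaging \eqref{e:messages} over $G$ then gives \eqref{e:closed} for $\bar x$.
\end{proof}

\paragraph{Reduction to a perturbed differential equation.} Consider all pairs $(x,Z)$ that satisfy $\dot H=\kappa(X-H)$ and \eqref{e:closed} with the constant just obtained, the equation for $x$ being required on all of $\bR$. This class is closed under forward time shifts. Associate with each pair the curve $z=(\Phi(x),h^x):\bR\to\cZ$ and the remainder $r=\dot z-F(z)$.

\begin{lemma}\label{l:ode}
For two such pairs and almost every $t\ge0$, with $C$ independent of $D$,
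\begin{equation}\label{e:AB}
|r(t)|\le C(\eps+e^{-at}),\qquad |r(t)-\tilde r(t)|\le C\eps\,(z-\tilde z)^*(t)+Ce^{-at}.
\end{equation}
The curves $z$ are $C$-Lipschitz on $\bR$, and for $t\ge0$
\begin{equation}\label{e:output}
|Z-z|(t)\le C(\eps+e^{-at}),\qquad |Z-\tilde Z|(t)+(x-\tilde x)^*(t)\le C(z-\tilde z)^*(t)+Ce^{-at}.
\end{equation}
\end{lemma}

\begin{proof}
Write $z=(y,h)$ and $f=x-y=R(x)+O(e^{-at})$. Then
\[
r=\big(y\,[\Gamma(y+f,h)-\Gamma(y,h)],\ \kappa f\big).
\]
Since $\Gamma$ is $C^2$, we get $|r|\le C|f|$ and $|r-\tilde r|\le C|f-\tilde f|+C|\tilde f|\,|z-\tilde z|$. By \eqref{e:Rsmall},
\[
(f-\tilde f)^*\le\eps(x-\tilde x)^*+Ce^{-at}\le\eps(z-\tilde z)^*+\eps(f-\tilde f)^*+Ce^{-at}.
\]
So $(f-\tilde f)^*\le2\eps(z-\tilde z)^*+Ce^{-at}$. This proves \eqref{e:AB} and the bound on $x-\tilde x$. The bounds on the first component of $Z$ follow from the second equation of \eqref{e:closed}. Those on the second follow by integrating $\dot H=\kappa(X-H)$ and $\dot h=\kappa(x-h)$, since $a<\kappa$.
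\end{proof}

\paragraph{Attraction.} Enlarge $\cK$ so that it contains a neighbourhood of the cycle. Choose compact subsets $\cK',\cK''$ of the basin such that, relative to $\cZ$, the set $\cK'$ is a neighbourhood of $\cK$ and $\cK''$ is a neighbourhood of $\cK'$. By \eqref{e:AB}, Proposition~\ref{p:memory} applies to the curves $z$ and the set $\cK''$ when $D$ is large. It provides a time $t_*$ independent of $D$. By \eqref{e:output} we may increase $t_*$ so that $Z(t_1)\in\cK'$ and $t_1\ge t_*$ imply $z(t_1)\in\cK''$.

For a product initial condition, Lemma~\ref{l:finite_time} shows that $Z(t)$ is within $C\eps e^{Ct}$ of the solution of \eqref{e:mf}. So there is a fixed time $t_{\mathrm{in}}\ge t_*$ such that, for large $D$ and all product initial conditions in $\cK$,
\begin{equation}\label{e:entry}
\text{a ball of fixed radius in $\cZ$ around }Z(t_{\mathrm{in}})\text{ lies in }\cK .
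\end{equation}
Fix one of these initial conditions. By Proposition~\ref{p:memory}(b) and \eqref{e:output}, there is $T_D$ such that $x(t+T_D)-x(t)$ and $Z(t+T_D)-Z(t)$ decay exponentially. Hence $x$ and $Z$ approach $T_D$-periodic functions $x_D$ and $p_D$ exponentially fast. The same statements give Theorem~\ref{thm:tree}(a), after a choice of the time origin. In particular $p_D$ is not constant, and it lies in the interior of $\cK$.

Part (a) of Proposition~\ref{p:memory} compares any other tree average with the one we fixed. Together with \eqref{e:output} it gives
\begin{equation}\label{e:attraction}
Z(t_1)\in\cK',\ t_1\ge t_*\quad\Longrightarrow\quad |Z(t)-p_D(t+\theta)|+|x(t)-x_D(t+\theta)|\le Ce^{-c(t-t_1)}\quad(t\ge t_1)
\end{equation}
for some $\theta$. From here to the end of Section~\ref{s:proofs}, constants may depend on $D$ unless we say otherwise.

\paragraph{The full law.} Take a product initial condition in $\cK$. By \eqref{e:entry} and \eqref{e:attraction}, $x(\cdot+kT_D)$ converges pointwise to $x_D(\cdot+\theta)$. By Lemma~\ref{l:joint} and dominated convergence, the joint law of finitely many spins at times $t_i+kT_D$ converges. The limit depends on the initial condition only through the shifted times $t_i+\theta$. Up to an error $O(e^{-\kappa t})$, the variable $h_v(t)$ is an exponentially weighted average of past spins. So all mixed moments of the variables $(\delta_{\sigma_v},h_v)$ converge as well. The law at time $t+kT_D$ thus converges weakly to a law $\mu^D_{t+\theta}$. This family is periodic and automorphism-invariant, and it is an orbit of the process by the Feller property. \qed

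\subsection{Proof of Theorem~\ref{thm:graphs}}

\begin{lemma}\label{l:shadow}
There are $A,\alpha'>0$ such that the following holds. Start on $G_n$ from any configuration, or from a product initial condition, and let $Z$ be the corresponding tree average. If $\tau\ge1$ and $Ce^{A\tau}n^{-\alpha'}\le\delta\le1$, then
\[
\PR\Big[\sup_{t\le\tau}|Z_n(t)-Z(t)|>\delta\Big]\le\frac{C\tau}{\delta}\exp\big(-c\,\delta^2e^{-2A\tau}n\big).
\]
The same holds for the rates of Proposition~\ref{p:messages}(c).
\end{lemma}

\begin{proof}
It suffices to treat the first component $M_n$ of $Z_n$, since the second is obtained by integration. By Lemma~\ref{l:size}(c) and Assumption~\ref{ass:graphs}, $|\bE M_n(t)-X(t)|\le Ce^{At}n^{-\alpha'}$.

The rates are Lipschitz and the graph is regular. So, under the basic coupling of two copies, the mean of $\sum_v(\ind\{\sigma_v\ne\tilde\sigma_v\}+|h_v-\tilde h_v|)$ grows at most by a factor $e^{At}$ in time $t$. Fix $t\le\tau$. Each coordinate of the martingale $s\mapsto\bE[M_n(t)\,|\,\mathcal F_s]$ is then a compensated sum of jumps of size at most $e^{A\tau}/n$, which occur at rate at most $Cn$. A martingale with jumps at most $j$ and predictable variation at most $V$ moves by $\delta$ with probability at most $2\exp(-\delta^2/(2V+2j\delta))$; see \cite[Lem.~2.1]{vdG}. This gives the exponential bound at time $t$. Random initial spins are handled by the bounded differences inequality, with the same Lipschitz constant.

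Finally, take a union bound over a time grid of mesh $c\delta$. The function $X$ is Lipschitz, and more than $\delta n/10$ jumps fall in one grid interval with probability at most $e^{-c\delta n}$.
\end{proof}

\begin{lemma}\label{l:lock}
Given $\delta,\ell>0$ there are $u,c>0$ such that, for large $n$ and any initial law, the following holds with probability at least $1-e^{-cn}$. If $Z_n(t_1)\in\cK$ for some $t_1\ge t_*$, then $Z_n(t)\in\cK$ and $\rho_\ell(t)\le\delta$ for all $t\in[t_1+2u,e^{cn}]$.
\end{lemma}

\begin{proof}
Decrease $\delta$ so that the $\delta$-neighbourhoods of $p_D$ and of $\cK$ lie in $\cK$ and $\cK'$ respectively. Choose $u$ such that $Ce^{-cu}\le\delta/2$ in \eqref{e:attraction}, and put $\tau=t_*+1+2u+\ell$. Let $Z^{(k)}$ be the tree average of the configuration at the integer time $k$. By Lemma~\ref{l:shadow} and the Markov property, for small $c$ we have, with probability at least $1-e^{-cn}$,
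\[
\sup_{s\le\tau}|Z_n(k+s)-Z^{(k)}(s)|\le\delta/2\qquad\text{for all }k\le e^{cn}.
\]
On this event suppose that $Z_n(t)\in\cK$ for some $t\in[t_*,e^{cn}]$, and take $k=\lfloor t-t_*\rfloor$. Then $Z^{(k)}(t-k)\in\cK'$. By \eqref{e:attraction}, $Z_n$ is within $\delta$ of a translate of $p_D$ on $[t+u,t+2u+\ell]$. In particular $\rho_\ell(t+u)\le\delta$, and $Z_n\in\cK$ on $[t+u,t+2u]$. Iterating this implication proves the lemma.
\end{proof}

By \eqref{e:entry} and Lemma~\ref{l:shadow}, $Z_n(t_{\mathrm{in}})\in\cK$ with probability at least $1-e^{-cn}$. Lemma~\ref{l:lock} now gives (a).

For (b), use Lemma~\ref{l:shadow} with $\tau=\gamma_1\log n$ and $\delta=n^{-\gamma_1}$, where $\gamma_1$ is small. Apply it to the product initial condition and to the configurations at all integer times $k\le n$. With probability tending to one all these estimates hold, and $Z_n(k+t_*)\in\cK$ for $k_0\le k\le n$, where $k_0$ is a constant. By \eqref{e:attraction}, for some $\gamma_2>0$ and some phases $\theta_k$,
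\[
|Z_n(t)-p_D(t+\theta_k)|\le n^{-\gamma_2}\qquad\text{for }t\in[k+\tau/2,k+\tau].
\]
The same holds on $[\tau/2,\tau]$ with the phase $\theta$ of Theorem~\ref{thm:tree}(b). Successive intervals overlap in more than a period. By periodicity, successive translates of $p_D$ therefore differ by at most $2n^{-\gamma_2}$ at all times. Summing these differences gives $|Z_n(t)-p_D(t+\theta)|\le Ctn^{-\gamma_2}$ for $\tau/2\le t\le n$. On this range $|Z(t)-p_D(t+\theta)|\le Ce^{-c\tau/2}$, while $|Z_n-Z|\le\delta$ on $[0,\tau]$. This proves (b) for small $\gamma$. \qed

\subsection{Proof of Theorem~\ref{thm:ising}}

The linearization of \eqref{e:mf} at the origin has trace $2(\beta-\beta_{\mathrm c})$ and determinant $2\kappa$; see \eqref{e:lienard}.

\paragraph{The case $\beta<\beta_{\mathrm c}$.} The origin is linearly stable and its basin is $\cZ$. By spin-flip symmetry, the product initial condition $(0,0)$ has $Z\equiv0$. Proposition~\ref{p:memory}(c) and \eqref{e:output} then give $|Z(t)|\le Ce^{-ct}$ for every tree average. To obtain (I), apply Lemma~\ref{l:shadow} to the configuration at time $t-t_0$, with $t_0$ large.

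\paragraph{The case $\beta>\beta_{\mathrm c}$.} The cycle is linearly stable by Lemma~\ref{l:lienard}. It remains to show that the system leaves the origin. Both eigenvalues there have positive real part. So we can choose a Euclidean structure on the plane, and $\omega,\delta_0>0$, such that
\[
\langle F(z)-F(\tilde z),z-\tilde z\rangle\ge\omega|z-\tilde z|^2\qquad\text{for }|z|,|\tilde z|\le4\delta_0,
\]
and such that this ball does not meet the cycle. Take $\cK=\{z\in\cZ:|z|\ge\delta_0\}$.

Let $\eta_1>0$ be small, and choose $t_1\ge t_*$ with $e^{-at_1}\le\eps\eta_1$. Perturb the rates as in Proposition~\ref{p:messages}(c), with $g$ a constant vector of size $\eta_1$ on $[t_1,t_1+l]$ and zero elsewhere. Here $l$ is a small constant. Let $Z$ and $Z^g$ be the two tree averages of the same configuration. We claim that there is $t_2$, independent of the configuration, such that one of them has norm at least $2\delta_0$ at some time in $[t_1,t_2]$.

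Suppose not. The proofs of Lemmas~\ref{l:homog} and \ref{l:ode} apply to the perturbed rates. By \eqref{e:output}, the curves $z$ and $z^g$ stay in the ball of radius $4\delta_0$ on $[t_1,t_2]$. Their difference $w=z^g-z$ vanishes up to time $t_1$. With $\hat w(t)=\sup_{s\le t}|w(s)|$, it satisfies
\[
\big|\dot w-(F(z^g)-F(z))-(g,0)\big|\le C\eps\,(\hat w+\eta_1)\qquad(t\ge t_1),
\]
where $C$ does not depend on $D$ or $\eta_1$. For small $l$ and $\eps$, the term $g$ dominates on $[t_1,t_1+l]$. Hence $|w|\ge\hat w/2\ge c\eta_1$ at time $t_1+l$, with $c$ independent of $D$ and $\eta_1$. As long as these two inequalities hold afterwards,
\[
\frac{\dd}{\dd t}|w|\ge\omega|w|-C\eps(\hat w+\eta_1)\ge\frac\omega2|w|,
\]
provided $D\ge D_0$, where $D_0$ does not depend on $\eta_1$. So $|w|$ increases, the inequalities persist, and $|w|$ exceeds $8\delta_0$ after a time $C\log(1/\eta_1)$. This proves the claim.

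By Lemma~\ref{l:shadow}, under one of the two dynamics $Z_n$ visits $\cK$ during $[t_1,t_2]$ with probability at least $1/2$. The rates are bounded below, so the density of the perturbed path law with respect to the original one has second moment at most $e^{C\eta_1^2n}$. By the Cauchy-Schwarz inequality, the original dynamics makes such a visit with probability at least $\frac14e^{-C\eta_1^2n}$, from every configuration. By the Markov property it does so between the times $t_*$ and $5nt_2e^{C\eta_1^2n}$, except with probability $e^{-n}$.

Let $c$ be the constant of Lemma~\ref{l:lock}, put $\eta'=\min\{\eta,c/2\}$, and choose $\eta_1$ with $C\eta_1^2<\eta'$. The lemma gives $\PR[\rho_\ell(e^{\eta'n})>\delta]\le e^{-cn}+e^{-n}$ from every configuration. The Markov property extends this to all later times, which proves (II).

Under a stationary law the same bound holds for $\rho_\ell(0)$, for all $\delta$ and $\ell$. So the laws of $Z_n$ are asymptotically supported on the translates of $p_D$, and every limit point is invariant under time shifts. The uniform law is the only such law on the circle of translates. \qed

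\section{The core of the dual process}\label{s:core}

In this section we prove Proposition~\ref{p:messages} and three lemmas used above. Constants depend only on $\Gamma$ and $\kappa$, unless stated otherwise.

\subsection{Graphical construction}

Choose $r_0>0$ with $r_0/|S|<\min\Gamma_{ss'}$. Choose $\Lambda$ so large that the stochastic matrix $q(z)$ with off-diagonal entries $(\Gamma_{ss'}(z)-r_0/|S|)/\Lambda$ has a strictly positive diagonal. Let $\Xi=\{(\delta_s,\delta_{s'}):s,s'\in S\}$, whose convex hull is $\cZ$. The next lemma is proved in Appendix~\ref{a:aux}.

\begin{lemma}\label{l:sampling}
There are a random integer $K\ge1$ with $\bE K^2<\infty$ and stochastic matrices $q_k(\xi_1,\dots,\xi_k)$, $\xi_i\in\Xi$, such that $\bE\,q_K(\xi_1,\dots,\xi_K)=q(z)$ whenever the $\xi_i$ are i.i.d.\ with mean $z$ and independent of $K$.
\end{lemma}

Attach to each vertex $v$ independent Poisson processes of \emph{marks}, on the whole time axis $\bR$.
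\begin{itemize}
\item \emph{Resets} occur at rate $r_0$. A reset gives the spin a uniformly distributed value.
\item \emph{Updates} occur at rate $\Lambda$. An update at time $u$ carries a copy of $K$ and $K$ pairs of \emph{arrows}. Each arrow points to an independent uniform neighbour $w$ of $v$ and has a target time $u-s$. The delay $s$ is zero for the first arrow of a pair and is an independent exponential variable of rate $\kappa$ for the second.
\end{itemize}
Only the marks at positive times act on the spins. The \emph{answer} to an arrow is $\sigma_w(u-s)$. If $u-s<0$, it is instead an independent draw from $h_v(0)$, which we regard as part of the data at $v$. The pairs of answers form $\xi_1,\dots,\xi_K$, and the new spin is drawn from row $\sigma_v(u-)$ of $q_K(\xi_1,\dots,\xi_K)$, using a uniform variable included in the mark.

We have $h_v(u)=e^{-\kappa u}h_v(0)+\int_0^u\kappa e^{-\kappa s}m_v(u-s)\,\dd s$. So, given the past, the $\xi_i$ are i.i.d.\ with mean $(m_v,h_v)$, and the jump rates are those of \eqref{e:model}. By Lemma~\ref{l:size}(c) below, each spin is determined by finitely many marks, so the construction is well defined.

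\subsection{The exploration and the size of its core}

A \emph{query} $(v,t)$ reads the marks of $v$ from time $t$ back to the last reset, inclusive. Each arrow that is read produces a new query at its target vertex and target time. The \emph{exploration} from $(v,t)$ is the set of all marks and arrows reached in this way, each counted once. We continue it through negative times. It does not depend on any spin values or on the values of the resets, and its law is covariant under time shifts and automorphisms.

The \emph{age} of a reset is $t$ minus its time. The age of an arrow is $t$ minus its target time. We fix $a=\min\{r_0,\kappa\}/3$.

\begin{definition}
An edge of $\bT_D$ is \emph{multiple} if at least two arrows of the exploration run along it, in either direction. The \emph{core} $\cC$ is the set of vertices joined to $v$ by a path of multiple edges. Its \emph{weight} $W$ is the sum of $e^{a\cdot\mathrm{age}}$ over all resets and arrows read at vertices of $\cC$. We let $W_1$ be the same sum over those read by the first query.
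\end{definition}

For an exploration started from finitely many queries, we define the core in the same way, after declaring multiple all edges of the subtree spanned by their vertices.

\begin{lemma}\label{l:size}
For large $D$ the following hold.
\begin{enumerate}[(a)]
\item $\bE W_1^2\le C$ and $\bE[W;\,\cC\ne\{v\}]\le CD^{-1/6}$. A given edge at $v$ is used with probability at most $C/D$.
\item For finitely many initial queries, almost surely only finitely many marks are read in the core.
\item For some $A$, the exploration from $(v,t)$ reaches distance $r$ at a nonnegative time with probability at most $e^{At}2^{-r}$, and it contains finitely many queries at nonnegative times. Consequently, if the ball of radius $r$ around $v$ in a $D$-regular graph is a tree, the laws of $\sigma_v(t)$ on that graph and on $\bT_D$, with the same initial data in the ball, differ by at most $Ce^{At}2^{-r}$.
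\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Domination.} Consider a branching random walk in which each particle has an independent family of children, distributed like the arrows read by one query. Each child steps to an independent uniform neighbour, and ages add up along lines of descent. Each particle also has one sterile child, which represents the reset and does not move.

Reveal the exploration query by query, in breadth-first order. A query reads unexplored Poisson marks until it meets a reset or an interval that was read before. If it meets such an interval, or starts inside one, all its remaining marks have already been read. In that case we complete its family with independent marks. The Poisson processes are fresh on the unexplored region, so this embeds the exploration in the branching random walk. Distinct arrows and resets correspond to distinct particles, with the same positions and ages. In particular the core of the exploration lies in the core of the branching random walk, defined by the edges that are crossed by at least two particles.

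Let $k$ be the number of fertile children of a particle, and $b=\bE k$. Let $W_j$ be the sum of $e^{a\cdot\mathrm{age}}$ over generation $j$, sterile particles included. The time back to the last reset is exponential with rate $r_0$. Since $2a<\min\{r_0,\kappa\}$ and $\bE K^2<\infty$, we get $\bE k^2\le\bE W_1^2<\infty$. Conditioning on the previous generation and using Minkowski's inequality gives $\|W_j\|_2\le\|W_1\|_2^{\,j}$.

\emph{Hitting a vertex.} To be at a given vertex at distance $r\ge1$ after $i$ steps, a simple random walk must make $(i+r)/2$ steps towards it. This has probability at most $2^iD^{-(i+r)/2}$. For $D\ge16b^2$, the expected number of particles that visit the vertex is therefore at most
\begin{equation}\label{e:hit}
\sum_{i\ge r}(2b)^iD^{-(i+r)/2}\le2\,(2b/D)^r .
\end{equation}
The case $r=1$ proves the last claim of (a).

\emph{Particles in the core.} Let $N_j$ be the number of fertile particles of generation $j$ located in the core of the branching random walk. We show that
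\begin{equation}\label{e:Nj}
\bE N_j\le2\,(4bD^{-1/3})^j .
\end{equation}
Summing over the lines of descent of length $j$ gives $\bE N_j=b^j\,\hat\PR[v_j\text{ is in the core}]$, where $\hat\PR$ is the following size-biased law. A distinguished line, the spine, performs a simple random walk $v=v_0,\dots,v_j$. For $i<j$, the spine particle at $v_i$ has a random number of other children, with mean $\bE[k(k-1)]/b$. They take independent steps and start ordinary branching random walks. The last spine particle starts an ordinary branching random walk from $v_j$. This gives $j+1$ \emph{side families}, which are independent given the spine.

Let $Y_i$ be the number of edges of the geodesic $[v,v_j]$ crossed by the side family attached at $v_i$. The trace of that family is connected. So these edges form an interval containing the point of the geodesic nearest to $v_i$. If $Y_i\ge2r-1$, the family visits one of at most two specified vertices at distance at least $r$ from $v_i$. By \eqref{e:hit}, with a modified first generation, this has probability at most $C(2b/D)^r$. With $\vartheta=D^{1/3}$ we obtain, for large $D$,
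\[
\hat\bE\big[\vartheta^{Y_i}\,\big|\,\text{spine}\big]\le1+C\sum_{r\ge1}(2b\vartheta^2/D)^r\le2 .
\]

Let $J$ be the number of steps of the spine towards $v$. The geodesic has $j-2J$ edges. At most $J$ of them are crossed more than once by the spine, since each such edge is crossed towards $v$. If $v_j$ is in the core, all the others must be crossed by side families, so $\sum_iY_i\ge j-3J$. Each step goes towards $v$ with conditional probability at most $1/D$. Markov's inequality gives
\[
\hat\PR[v_j\text{ is in the core}]\le2^{j+1}\vartheta^{-j}\,\hat\bE\,\vartheta^{3J}\le2^{j+1}\vartheta^{-j}(1+\vartheta^3/D)^j=2\,(4D^{-1/3})^j ,
\]
which proves \eqref{e:Nj}.

\emph{Conclusion.} We have $W\le W_1+\sum_{j\ge1}W_{j+1}\ind\{N_j>0\}$. Also, $\cC\ne\{v\}$ forces $N_j>0$ for some $j\ge1$. By the Cauchy-Schwarz inequality and \eqref{e:Nj},
\[
\bE[W;\,\cC\ne\{v\}]\le\|W_1\|_2\Big(\sum_{j\ge1}\bE N_j\Big)^{1/2}+\sum_{j\ge1}\|W_1\|_2^{\,j+1}(\bE N_j)^{1/2}\le CD^{-1/6}.
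\]
This proves (a).

For (b), run the spine argument from each initial query. The branching random walks of the other queries are finitely many additional side families, and boundedly many edges of the geodesic are multiple by declaration. So \eqref{e:Nj} holds up to a factor that depends on the queries and on $D$, but not on $j$. Hence $\sum_jN_j<\infty$ almost surely.

For (c), the ages of the children are strictly positive. Choose $A$ so that the sum of $e^{-A\cdot\mathrm{age}}$ over the first generation has mean at most $1/2$. The expected number of particles of generation $r$ with age at most $t$ is then at most $e^{At}2^{-r}$. For the last claim, use the same marks inside the ball on both graphs.
\end{proof}

\subsection{Proof of Proposition~\ref{p:messages}}

For a directed edge $e=(u,v)$, let $\bT_e$ be the component of $v$ after this edge is removed. Let $O_e(t)$ be the event that the exploration from $(v,t)$ contains no arrow from $v$ to $u$. Its probability $\chi$ does not depend on $e$ or $t$, and $\chi\ge1-C/D$. For $t\ge0$ define
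\[
x_e(t)=\PR[\sigma_v(t)=\cdot\mid O_e(t)],
\]
and let $x_e(t)$ be uniform for $t<0$. The events $O_e(t)$ and $O_e(t)\cap\{\sigma_v(t)=s\}$ depend only on the marks and initial data in $\bT_e$.

\paragraph{Decomposition at the core.} Explore from $(v,t)$. Call an arrow an \emph{exit} if it points from $\cC$ to its complement. The exits lie on distinct directed edges $e_1,\dots,e_N$, all pointing away from $v$. Let $s_1,\dots,s_N$ be their ages.

Fix a finite subtree $U\ni v$. Run the exploration using only the marks in $U$, without following the arrows that leave $U$. Let $E_U$ be the event that, in this restricted exploration, every edge of $U$ is multiple and every boundary edge carries at most one arrow. On $E_U$, write $(e_i,s_i)$ for the edges and ages of the outgoing arrows. Then
\begin{equation}\label{e:cut}
\{\cC=U\}=E_U\cap\bigcap_iO_{e_i}(t-s_i).
\end{equation}
Indeed, on the right-hand side nothing returns to $U$. The restricted exploration then contains all arrows on the edges of $U$ and of its boundary, so $\cC=U$. Conversely, let $\cC=U$. An arrow entering $U$ would use a boundary edge that was already crossed outwards, making it multiple. So there is no such arrow. Hence the restricted exploration finds all arrows that start in $U$, and each outer subtree receives at most one query, which never leads back.

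The event $E_U$ depends only on the marks in $U$, and the subtrees $\bT_{e_i}$ are disjoint from $U$ and from each other. By \eqref{e:cut}, \emph{given $\cC=U$ and all data in $U$, the answers to the exits with nonnegative target time are independent, with laws $x_{e_i}(t-s_i)$.} On $\{\cC=U\}$, the event $O_{(u,v)}(t)$ is determined by the marks in $U$, so we may condition on it too.

The spin $\sigma_v(t)$ is a function of the data in the core and of these answers. Suppose that all ages counted in $W$ are less than $t$. Then the initial data in the core play no role: we obtain $\sigma_v(t)$ by evaluating the finitely many marks read in the core in chronological order, starting from the resets and the answers to the exits. This evaluation defines a map $S^N\to S$ whatever the ages are. Let $Q(y_1,\dots,y_N)\in\cP$ be the law of its output when the inputs are independent with laws $y_i$ and the values of the resets are averaged out. Put
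\[
Q[x]=Q\big(x_{e_1}(t-s_1),\dots,x_{e_N}(t-s_N)\big).
\]
Some age is at least $t$ with probability at most $e^{-at}\bE W\le Ce^{-at}$. Therefore, for $e=(u,v)$,
\begin{equation}\label{e:exact}
x_e(t)=\chi^{-1}\bE\big[Q[x];\,O_e(t)\big]+O(e^{-at}),\qquad X_v(t)=\bE\,Q[x]+O(e^{-at}).
\end{equation}

\paragraph{Comparison with the mean-field map.} Define $Q_1[x]$ in the same way from the marks read by the first query alone, treating each of its arrows as a separate input. The directions of these arrows are independent and uniform, and $Q_1$ is affine in each input. Averaging over the directions therefore replaces each $x_{(v,w)}$ by $x_{[v]}$. The result is the law of a single spin whose arrows receive independent answers with law $x_{[v]}$ at their target times. By Lemma~\ref{l:sampling} this spin is a Markov chain with rates $\Gamma(x_{[v]},h^{x_{[v]}})$. Hence $\bE\,Q_1[x]=\Phi(x_{[v]})(t)$.

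If $\cC=\{v\}$, then $Q[x]=Q_1[x]$. Put $\Omega=O_e(t)\cap\{\cC=\{v\}\}$. Then \eqref{e:exact} becomes \eqref{e:messages} with
\begin{align*}
R_e(x)(t)&=(\chi^{-1}-1)\,\bE\big[Q_1[x];\Omega\big]+\chi^{-1}\bE\big[Q[x];O_e(t)\setminus\Omega\big]-\bE\big[Q_1[x];\Omega^c\big],\\
R'_v(x)(t)&=\bE\big[Q[x]-Q_1[x];\,\cC\ne\{v\}\big].
\end{align*}
These formulas make sense for every family $x$, and they have the symmetries stated in (a). Since $1\le W_1\le W$, Lemma~\ref{l:size}(a) and the Cauchy-Schwarz inequality give
\begin{equation}\label{e:weights}
(\chi^{-1}-1)\,\bE W_1+\bE[W;\,\cC\ne\{v\}]+\bE[W_1;\Omega^c]\le CD^{-1/6}.
\end{equation}
This bounds $R_e$ and $R'_v$ and proves (a).

Coupling the inputs one by one gives $|Q[x]-Q[\tilde x]|\le C\sum_i|x_{e_i}-\tilde x_{e_i}|(t-s_i)$, and the same holds for $Q_1$. This yields the bound on $\Phi$ in (b), with $L=C\,\bE W_1$. In $R_e$, each input edge is either the reversal of $e$ or is reached from $e$ by $j\ge1$ non-backtracking steps. The automorphisms that fix $e$ act transitively on the edges with a given $j$. So these edges are averaged by $B_j$, against a measure $\nu_j$ on the ages, and \eqref{e:weights} bounds $\sum_j\int e^{as}\nu_j(\dd s)$. For $R'_v$ use the automorphisms that fix $v$, and add the resulting measures to the $\nu_j$. This proves (b).

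The perturbation in (c) amounts to adding $g(t)/r_0$ to the law of the value of a reset at time $t\ge0$. The exploration is unchanged, so the whole argument applies. At most $W$ resets enter $Q$, and at most $W_1$ enter $Q_1$. These maps thus change by at most $CW\|g\|_\infty$ and $CW_1\|g\|_\infty$, and \eqref{e:weights} gives (c). \qed

\medskip

We record two more consequences of the decomposition, both for product initial conditions.

\begin{lemma}\label{l:finite_time}
$Z(t)$ is within $C\eps e^{Ct}$ of the solution of \eqref{e:mf} with the same initial value.
\end{lemma}

\begin{proof}
Keep the initial data in the evaluation of the first query. By the decomposition, and since $\PR[\Omega^c]\le C\eps$, both $x(t)$ and $X(t)$ are within $C\eps$ of $y(t)$. Here $\dot y=y\,\Gamma(x,h)$ and $\dot h=\kappa(x-h)$, with $(y,h)(0)=Z(0)$. Gronwall's inequality concludes.
\end{proof}

\begin{lemma}\label{l:joint}
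Fix vertices $v_i$ and times $t_i$, $1\le i\le k$. There are a random finite $N$, random real numbers $s_1,\dots,s_N$ and a random multi-affine map $Q$ from $\cP^N$ to laws on $S^k$, whose joint law does not depend on the initial condition, such that the law of $(\sigma_{v_i}(t+t_i))_{i\le k}$ is
\[
\bE\,Q\big(x(t-s_1),\dots,x(t-s_N)\big)+o(1)\qquad\text{as }t\to\infty.
\]
\end{lemma}

\begin{proof}
Explore from the $k$ queries together. Identity \eqref{e:cut} holds for the subtrees $U$ that contain all the $v_i$. By Lemma~\ref{l:size}(b), the probability that a mark or arrow read in the core reaches a negative time tends to zero.
\end{proof}

\appendix

\section{Appendix: Limit cycles perturbed by a fading memory}\label{a:memory}

Consider a family of uniformly Lipschitz curves $z:\bR\to\cZ$, closed under forward time shifts, whose remainders $r=\dot z-F(z)$ satisfy \eqref{e:AB}. The following argument is a version of the classical proof of asymptotic phase that uses only these bounds.

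\begin{proposition}\label{p:memory}
Let $p$ be a linearly stable cycle with period $T$, and let $\cK''$ be a compact subset of its basin. There are $\eps_0,t_*,C,c>0$, depending only on $F$, $p$, $\cK''$, $a$, the Lipschitz constant and the constant in \eqref{e:AB}, such that the following holds for $\eps\le\eps_0$. Let $z(t_1),\tilde z(\tilde t_1)\in\cK''$ with $t_1,\tilde t_1\ge t_*$.
\begin{enumerate}[(a)]
\item There is $\theta$ with $|\theta|\le C$ such that $\big(z(t_1+\cdot)-\tilde z(\tilde t_1+\theta+\cdot)\big)^*(t)\le Ce^{-ct}$ for $t\ge0$.
\item There is $T'>0$ such that $(z(\cdot+T')-z)^*(t)$ decays exponentially. As $\eps\to0$, one can take $T'\to T$, and a translate of the periodic limit of $z$ tends to $p$ locally uniformly.
\item Statement (a) also holds, with $\theta=0$, when $p$ is an equilibrium whose eigenvalues all have negative real part.
\end{enumerate}
\end{proposition}

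\begin{proof}
\emph{Confinement.} Let $\delta>0$ be small. In some fixed time the flow of $F$ brings both $\cK''$ and the $\delta$-neighbourhood of the cycle within $\delta/2$ of the cycle. Apply Gronwall's inequality on successive intervals of that length. If $\eps$ and $e^{-at_*}$ are small, we find that $z$ stays within $C\delta$ of the cycle after time $t_1+C_\delta$. The same holds for $\tilde z$.

\emph{Contraction.} Put $\Delta(t,t')=\sup_{s\ge0}e^{-as}|z(t-s)-\tilde z(t'-s)|$. We claim that there are $\tau\ge2$ and $\delta_0>0$ such that the following holds for small $\eps$ and large $t_*$. If $t,t'\ge t_*$, if $z(t)$ is within $\delta_0$ of the cycle, and if $\Delta=\Delta(t,t')\le\delta_0$, then
\begin{equation}\label{e:contract}
\Delta(t+\tau,t'+\tau+\varphi)\le\tfrac12\Delta+C_\tau E,\qquad E=e^{-a\min\{t,t'\}},
\end{equation}
for some $\varphi$ with $|\varphi|\le C\Delta\le1$.

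Shift $p$ so that $|z(t)-p(0)|\le\delta_0$. By Gronwall's inequality, for $0\le s\le\tau+1$ the curves $z(t+s)$ and $\tilde z(t'+s)$ are within $\psi=C_\tau(\delta_0+\eps+e^{-at_*})$ of $p(s)$, and their derivatives are within $\psi$ of $\dot p(s)$. Let $w(s)=z(t+s)-\tilde z(t'+s)$. Apply the second bound of \eqref{e:AB} after shifting one of the curves by $|t-t'|$. Gronwall's inequality gives $w^*(s)\le C_\tau(\Delta+E)$ on $[0,\tau]$, and then
\[
\dot w=DF(p(s))\,w+O_\tau(\psi\Delta+E).
\]
By Floquet theory and variation of constants, there is $\varphi$ with $|\varphi|\le C\Delta$ such that
\[
w(s)=\varphi\,\dot p(s)+O(e^{-cs}\Delta)+O_\tau(\psi\Delta+E),\qquad0\le s\le\tau .
\]
Only the last term has a constant that depends on $\tau$. The increment $\tilde z(t'+s+\varphi)-\tilde z(t'+s)$ equals $\varphi\,\dot p(s)+O(\psi\Delta)$ for $1\le s\le\tau$, and it is $O(\Delta)$ for every $s$. So the shift by $\varphi$ cancels the first term of $w$ on $[1,\tau]$. Times $s\le1$ carry the additional discount $e^{-a(\tau-1)}$. Hence
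\[
\Delta(t+\tau,t'+\tau+\varphi)\le\big(Ce^{-\min\{a,c\}\tau}+C_\tau\psi\big)\Delta+C_\tau E .
\]
Choosing first $\tau$ and then $\delta_0$, $\eps$ and $t_*$ proves \eqref{e:contract}.

\emph{Iteration.} Take $t_*$ so large that $C_\tau e^{-at_*}\le\delta_0/2$. By confinement, \eqref{e:contract} can be iterated indefinitely. The successive distances and shifts are at most $C(\Delta+E)e^{-cj}$. Let $\bar\varphi$ be the sum of the shifts. The function $\Delta(\cdot,\cdot)$ is Lipschitz, and $\Delta(t-s,t'-s)\le e^{as}\Delta(t,t')$ for $s\ge0$. It follows that
\begin{equation}\label{e:iterated}
|\bar\varphi|\le C(\Delta+E),\qquad\Delta(t+s,t'+\bar\varphi+s)\le Ce^{-cs}\quad(s\ge0).
\end{equation}

\emph{Starting the iteration.} Suppose that $z(t-\tau_1)$ and $\tilde z(t'-\tau_1)$ are within $\delta$ of the same point of the cycle, at times later than $t_*$. Gronwall's inequality gives
\[
\Delta(t,t')\le Ce^{-a\tau_1}+C_{\tau_1}\big(\delta+\eps+e^{-a\min\{t,t'\}}\big).
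\]
This is as small as we wish if $\tau_1$ is large and then $\delta$, $\eps$ and $e^{-at_*}$ are small. Once confined, each curve passes close to every point of the cycle within one period. So we can find such $t$ and $t'$ within bounded distance of $t_1$ and $\tilde t_1$, and \eqref{e:iterated} gives (a).

For (b), take $\tilde z=z$ and $t'=t+T$ with $t$ large, and put $T'=T+\bar\varphi$. As $\eps\to0$ we can make $\Delta+E$ tend to zero, so $T'\to T$. The convergence to $p$ follows from confinement and Gronwall's inequality. For (c), repeat the argument with $\dot p=0$ and $\varphi=0$.
\end{proof}

\section{Appendix: Sampling representation and stability of the Li\'enard cycle}\label{a:aux}

\paragraph{Proof of Lemma~\ref{l:sampling}.} The lemma is a non-adaptive Bernoulli factory in the spirit of \cite{KO,NP}. We use the Poisson estimator of an exponential, as in \cite{BPRF}.

Let $\Pi$ be the matrix with all entries $1/|S|$. After a smooth cutoff we may write $q(z)-\Pi=\sum_k\hat q_ke^{ik\cdot z}$ on $\cZ$. Here $k\in\bZ^{2|S|}$, and the matrices $\hat q_k$ have zero row sums and decay faster than any power. Put $l_k=1+|k|^2$ and
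\[
f_N(\xi_1,\dots,\xi_N)=\operatorname{Re}\sum_k\hat q_k\,e^{-l_k}\frac{l_k^N}{N!}\prod_{j=1}^N\Big(1+\frac{i\,k\cdot\xi_j}{l_k}\Big).
\]
For $\xi_j\in\cZ$, each factor has modulus at most $1+1/l_k$. Let $\|f_N\|$ be the supremum of the moduli of the entries of $f_N$. Then
\[
\sum_N(1+N^2)\|f_N\|\le C\sum_k|\hat q_k|\,l_k^2<\infty,\qquad\sum_Nf_N(z,\dots,z)=q(z)-\Pi .
\]
Since $f_N$ is affine in each argument, its mean under i.i.d.\ inputs of mean $z$ is $f_N(z,\dots,z)$.

Choose $\eta>0$ such that all entries of $q$ are at least $3\eta$. Choose $M$ such that $\varsigma=\sum_{N>M}\|f_N\|\le\eta/|S|$. For each $N>M$, with probability $\eta\|f_N\|/\varsigma$, take $N$ samples and use the stochastic matrix $\Pi+\varsigma f_N/(\eta\|f_N\|)$. If $\varsigma=0$, use $\Pi$ with probability $\eta$ instead. These choices contribute $\eta\Pi+\sum_{N>M}f_N(z,\dots,z)$ to the mean.

What remains is $f(z,\dots,z)$, where $f=(1-\eta)\Pi+\sum_{N\le M}f_N$ is a multi-affine function of $M$ arguments. Its row sums are $1-\eta$, and all entries of $f(z,\dots,z)$ are at least $\eta$ for $z\in\cZ$. Take $M'$ samples and average $f$ over all ordered $M$-tuples of distinct samples. This average has mean $f(z,\dots,z)$. It differs by $O(1/M')$ from the average over all tuples, which is $f(\bar\xi,\dots,\bar\xi)$, with $\bar\xi\in\cZ$ the sample mean. So it is nonnegative for large $M'$. Divide it by $1-\eta$ and use it with probability $1-\eta$. The number of samples has a finite second moment. \qed

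\begin{lemma}\label{l:lienard}
For the Ising model with dissipation, every non-constant periodic solution of \eqref{e:mf} is linearly stable.
\end{lemma}

\begin{proof}
The equations are $\dot m=2(\tanh\zeta-m)$ and $\dot h=\kappa(m-h)$, with $\zeta=\beta(m-h)$. In the variables $\zeta$ and $w=-2\beta h$ they take the Li\'enard form used in \cite{DFR,CK}:
\begin{equation}\label{e:lienard}
\dot\zeta=w-f(\zeta),\qquad\dot w=-2\kappa\zeta,\qquad f(\zeta)=(2+\kappa)\zeta-2\beta\tanh\zeta .
\end{equation}
The nontrivial multiplier of a $T$-periodic solution is $\exp(-\int_0^Tf'(\zeta)\,\dd t)$. We use the classical comparison of the flow with dilations. The function $I=w\dot\zeta-\zeta\dot w$ satisfies
\[
\dot I+f'(\zeta)\,I=2\kappa\zeta\big(\zeta f'(\zeta)-f(\zeta)\big)=4\kappa\beta\,\zeta\Big(\tanh\zeta-\frac{\zeta}{\cosh^2\zeta}\Big),
\]
which is positive for $\zeta\ne0$. Since $w$ is periodic, $\zeta$ vanishes at some time, which we take to be $0$. Then $I(0)=w(0)^2>0$. Integrating over a period gives $\exp(\int_0^Tf'(\zeta)\,\dd t)\,I(0)>I(0)$, so the multiplier is less than $1$.
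\end{proof}

\end{document}
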